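\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\cc}{\mathsf{c}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
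\DeclareMathOperator{\cond}{cond}

\begin{document}

\title[Positive Lyapunov exponents over bases of positive entropy]{Typical cocycles on noncompact semisimple Lie groups have a positive Lyapunov exponent over every base of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any ergodic measure of positive entropy of a $C^{1+\alpha}$ diffeomorphism, an open and dense set of cocycles on a noncompact semisimple Lie group has a positive Lyapunov exponent. This holds in every regularity from H\"older to $C^\infty$, and almost every perturbation of a finite-dimensional family of cocycles avoids zero exponents altogether. Neither hyperbolicity nor local product structure is assumed. The statement fails for some hyperbolic measures of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an ergodic transformation of a probability space $(M,\mu)$ and let $A$ be a bounded measurable map from $M$ to a group $G$ of matrices of determinant one. The \emph{top Lyapunov exponent} of the cocycle $(A,f)$ is the almost sure growth rate
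\[
\lambda_1(A)=\lim_{n\to\infty}\frac1n\log\|A^{(n)}(x)\|,\qquad A^{(n)}(x)=A(f^{n-1}x)\cdots A(x).
\]
It is nonnegative, and we ask which bases $(f,\mu)$ make it positive for most $A$. Some regularity of $A$ is needed, since zero exponents can be locally generic among continuous cocycles \cite{Bochi}.

One line of work starts from Furstenberg's theorem on independent products \cite{Furstenberg} and rests on the invariance principle \cite{Ledrappier,BGV,AV}. Viana \cite{Viana} proved that positivity is open and dense among H\"older or smooth cocycles in $\mathrm{SL}(d,\R)$ or $\mathrm{SL}(d,\mathbb C)$, and fails only in infinite codimension, when $\mu$ is a non-atomic hyperbolic measure with local product structure. Bessa, Bochi, Cambrainha, Matheus, Varandas and Xu \cite{BBCMVX} extended this to noncompact semisimple algebraic groups acting irreducibly; see also \cite{BV}. Theirs is the closest result to ours. For fiber bunched cocycles, simplicity of the spectrum is known over similar bases \cite{BPV}. Over volume preserving partially hyperbolic maps, accessibility can take the place of product structure \cite{ASV}.

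A second line of work uses Kotani theory \cite{Simon}. Avila \cite{Avila} showed that positivity is dense over every non-periodic base when $G=\mathrm{SL}(2,\R)$, and Xu \cite{Xu} treated the symplectic and some related groups. These results do not give an open set, and they do not cover $\mathrm{SL}(d,\R)$ for $d\ge3$.

We prove that positive entropy alone gives open and dense positivity, for all the groups of \cite{BBCMVX} and many others, in the H\"older, $C^r$ and $C^\infty$ topologies. The measure may have zero exponents for $Df$ and need not have any product structure. We also show that the entropy hypothesis cannot be dropped, even for fully supported measures of Anosov diffeomorphisms.

As in \cite{Viana}, zero exponents yield a measurable family of probabilities that is invariant under stable and unstable holonomies. Without product structure, this family cannot be evaluated along a homoclinic loop. We contradict its existence by an average over long open paths of stable and unstable plaques. The difficulty is that a $C^r$-small perturbation with $K$ independent parameters has amplitude only $K^{-R}$, with $R$ growing with $r$. The main new point is that noncommutativity amplifies such a perturbation. Along suitable paths, the Taylor coefficient of order $D$ of the holonomy has size at least $K^{cD\log D}$, which beats $K^{RD}$ once $D$ is large.

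\section{Precise setting}

\subsection{Cocycles and their exponents}

Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a compact manifold $M$ and let $\mu$ be an ergodic invariant probability. We fix an embedding $M\subset\R^N$ and use the Euclidean distance.

Let $G$ be a closed subgroup of $\mathrm{GL}(d,\mathbb C)$, with real Lie algebra $\mathfrak g$. For an integer $r\ge0$ and $\nu\in[0,1]$ with $r+\nu>0$, let $C^{r,\nu}(M,G)$ be the space of $C^r$ maps whose $r$-th derivative is $\nu$-H\"older, with its usual metric. Write $\lambda_1(A)\ge\dots\ge\lambda_d(A)$ for the Lyapunov exponents with respect to $\mu$, and put
\[
\sZ=\{A\in C^{r,\nu}(M,G):\ \lambda_1(A)=\lambda_d(A)\}.
\]
If $G\subset\mathrm{SL}(d,\mathbb C)$, then $A\notin\sZ$ means exactly that $\lambda_1(A)>0$.

\subsection{Statement of the results}

Our only assumption on the group is
\begin{equation}\tag{H}\label{H}
\mathfrak g\text{ has a subalgebra isomorphic to }\mathfrak{sl}(2,\R).
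\end{equation}
It holds for every noncompact semisimple group with finitely many components, and so for every group considered in \cite{BBCMVX}.

\begin{maintheorem}\label{A}
Assume \eqref{H} and $h_\mu(f)>0$. Then $\lambda_1(A)>\lambda_d(A)$ for all $A$ in an open and dense subset of $C^{r,\nu}(M,G)$. The same holds in $C^\infty(M,G)$.
\end{maintheorem}

The next theorem says that $\sZ$ has infinite codimension, in the sense that typical families with any finite number of parameters miss it.

\begin{maintheorem}\label{B}
Assume \eqref{H}. Every neighborhood of the constant map $\Id$ in $C^{r,\nu}(M,G)$ carries a compactly supported probability $\Prob$, independent of $f$ and $\mu$, with the following property. Suppose that $h_\mu(f)>0$ and that $\mathscr C\subset C^{r,\nu}(M,G)$ is compact and has finite upper box dimension for the $C^0$ distance. Then for $\Prob$-almost every $\Psi$,
\[
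\lambda_1(A\Psi)>\lambda_d(A\Psi)\quad\text{for every }A\in\mathscr C.
\]
\end{maintheorem}

Here $A\Psi$ is the pointwise product. Taking $\mathscr C$ to be a point shows that the complement of $\sZ$ is prevalent, in the multiplicative version of the sense of \cite{HSY}. In \cite{Viana,BBCMVX}, infinite codimension means local containment in stratified sets of large codimension. We do not claim that form here.

Since $\Prob$ does not depend on the measure, Fubini's theorem gives a non-ergodic version.

\begin{corollary}
Assume \eqref{H}, and let $\mu'$ be an invariant probability almost all of whose ergodic components have positive entropy. For every $A\in C^{r,\nu}(M,G)$ and $\Prob$-almost every $\Psi$, the extremal exponents of $A\Psi$ are distinct at $\mu'$-almost every point.
\end{corollary}

The measures of \cite{Viana,BBCMVX} have positive entropy (Remark~\ref{r.lps}). Hyperbolicity and absence of atoms, on the other hand, are not enough.

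\begin{proposition}\label{p.sharp}
Let $f$ be a hyperbolic toral automorphism and let $r\ge1$. There is an ergodic, non-atomic, fully supported measure $\mu$ such that $\lambda_1=0$ on a residual subset of the open set
$\mathscr E=\{A\in C^r(M,\mathrm{SL}(2,\R)):|\operatorname{tr}A(0)|<2\}$.
\end{proposition}

\section{Proofs}

Subsections \ref{s.hol} and \ref{s.dis} adapt the tools of \cite{Viana}. Subsections \ref{s.lie}--\ref{s.active} contain the amplification argument and involve no dynamics. Subsections \ref{s.pert} and \ref{s.paths} construct and analyze the perturbation, and the last two subsections conclude. We assume \eqref{H} and $h_\mu(f)>0$, except in Remark~\ref{r.lps} and Subsection~\ref{s.sharp}.

\subsection{Holonomies}\label{s.hol}

We use the following results of Ledrappier and Young \cite[Sections 3, 5 and 7]{LY}, which hold for $C^{1+\alpha}$ diffeomorphisms by \cite{Brown}. There is a measurable partition $\xi^s$, with conditional measures $\mu^s_x$, such that for almost every $x$:
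\begin{enumerate}
\item[(P1)] $\xi^s(x)$ is a relatively compact neighborhood of $x$ in its Pesin stable manifold;
\item[(P2)] $f(\xi^s(x))\subset\xi^s(fx)$, the join $\bigvee_{n\ge0}f^n\xi^s$ is the partition into points, and $H_\mu(f\xi^s\mid\xi^s)=h_\mu(f)$;
\item[(P3)] with $\dist^s$ the distance in the leaves,
\[
\lim_{\varepsilon\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu^s_x\{y:\dist^s(f^{-i}x,f^{-i}y)<\varepsilon\text{ for }0\le i<n\}=h_\mu(f).
\]
\end{enumerate}
Replacing $f$ by $f^{-1}$ gives $\xi^u$ and $\mu^u_x$. The symbol $*$ stands for $s$ or $u$.

\begin{remark}\label{r.lps}
If $h_\mu(f)=0$, then $\xi^s$ and $\xi^u$ are the partition into points, by (P2). By (P1), some set of full measure then meets each stable and each unstable manifold in a countable set. If $\mu$ is hyperbolic with local product structure, Fubini's theorem shows that both factors are atomic, so $\mu$ has an atom.
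\end{remark}

Entropy enters only through the next lemma. Its second assertion is known; see \cite{Saussol}.

\begin{lemma}\label{l.entropy}
There is $\kappa>0$ such that, for almost every $x$ and all sufficiently small $\rho$,
\[
\mu^*_x(B(x,\rho))\le\rho^\kappa\qquad\text{and}\qquad f^ix\notin B(x,\rho)\ \text{ for }0<|i|\le\rho^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $L>1$ be a Lipschitz constant for $f^{\pm1}$. The set in (P3) contains the leaf ball of radius $\varepsilon L^{-n}$. By (P1), the leaf distance and the ambient distance are comparable on each atom. This gives the first assertion.

Almost every translate of a fine cubical grid defines a partition $\mathcal P$ with $h_\mu(f,\mathcal P)>0$, such that the $\varepsilon$-neighborhood of the walls has measure $O(\varepsilon)$. By Borel--Cantelli, for almost every $x$ and large $n$, the points $x,\dots,f^{n-1}x$ are at distance more than $2^{-n}$ from the walls. So $B(x,(2L)^{-n})$ lies in the atom of $\bigvee_{i=0}^{n-1}f^{-i}\mathcal P$ containing $x$. By \cite{OW}, the first return time of $x$ to this atom is $\exp(nh_\mu(f,\mathcal P)+o(n))$. The same argument applies to $f^{-1}$.
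\end{proof}

Put $\vartheta=\min(r+\nu,1)$ and $B^{(-n)}(x)=B^{(n)}(f^{-n}x)^{-1}$. Below, the sign $\pm$ is $+$ for $*=s$ and $-$ for $*=u$.

\begin{lemma}\label{l.hol}
For each $A_0\in\sZ$ there are a ball $\sU$ around $A_0$, constants $C,c>0$, and unions $\Lambda^*$ of atoms of $\xi^*$ with $\mu(\Lambda^*)>9/10$, such that the following holds. If $B\in\sU$ and $y,z$ lie in the same atom of $\xi^*$ in $\Lambda^*$, then there is $H^*_{B,y,z}\in G$ with
\begin{equation}\label{e.hol}
\|H^*_{B,y,z}-B^{(\pm n)}(z)^{-1}B^{(\pm n)}(y)\|\le Ce^{-cn}\dist(y,z)^\vartheta\qquad\text{for all }n\ge0.
\end{equation}
\end{lemma}

\begin{proof}
We treat $*=s$. By (P1) and the stable manifold theorem, there are $\chi_0>0$ and a finite measurable function $C(x)$ such that
\[
\dist(f^ny,f^nz)\le C(x)e^{-\chi_0n}\dist(y,z)\qquad\text{for }y,z\in\xi^s(x),\ n\ge0.
\]
Put $\theta=\chi_0\vartheta/2$ and $\cond g=\|g\|\|g^{-1}\|$. As $A_0\in\sZ$, we have $\int\log\cond A_0^{(n_0)}d\mu<n_0\theta/2$ for some $n_0$. Take $\sU$ so small that the $\vartheta$-H\"older norms of $B^{\pm1}$ are bounded on it and
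$\log\cond B^{(n_0)}\le\log\cond A_0^{(n_0)}+n_0\theta/2$.
By subadditivity and Birkhoff's theorem we may increase $C(x)$ so that
\begin{equation}\label{e.dom}
\cond B^{(n)}(x)\le C(x)e^{\theta n}\qquad\text{for all }B\in\sU,\ n\ge0.
\end{equation}
Let $\Lambda^s$ be the union of the atoms in which $\{C(\cdot)\le C_0\}$ has positive conditional measure, with $C_0$ large.

The matrices $H_n=B^{(n)}(z)^{-1}B^{(n)}(y)$ satisfy
\[
H_n^{-1}H_{n+1}=B^{(n)}(y)^{-1}\,B(f^nz)^{-1}B(f^ny)\,B^{(n)}(y).
\]
If \eqref{e.dom} holds at $y$ with a uniform constant, then this matrix and its inverse are $\Id+O(e^{-\theta n}\dist(y,z)^\vartheta)$. Hence $H_n^{\pm1}$ are bounded and \eqref{e.hol} follows. Applying this to one point $y$ of the atom with $C(y)\le C_0$ shows that \eqref{e.dom} holds at every point of the atom, with a uniform constant. So the argument applies to all $y,z$.
\end{proof}

\subsection{Disintegrations}\label{s.dis}

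Write the quotient of $\mathfrak g$ by its radical as a sum of simple ideals, $\mathfrak l=\fs_1\oplus\dots\oplus\fs_k$. By \eqref{H} we may assume that $\fs:=\fs_1$ contains $\mathfrak{sl}(2,\R)$. By Levi's theorem we may also regard $\fs$ as a subalgebra of $\mathfrak g$.

The adjoint action of $G$ permutes the ideals $\fs_i$. So it preserves the compact set
\[
\mathcal F=\mathbb P(\fs_1)\times\dots\times\mathbb P(\fs_k)\subset\mathbb P(\textstyle\bigwedge^k\mathfrak l).
\]
Let $S\subset\mathrm{GL}(\fs)$ be the connected adjoint group of $\fs$. The identity component $G^0$ acts on the first factor of $\mathcal F$ through a smooth homomorphism $\varrho\colon G^0\to S$, and $\varrho(e^t)=e^{\ad t}$ for $t\in\fs$.

\begin{lemma}\label{l.ip}
For each $B\in\sU\cap\sZ$ there are a measurable family $(m_x)$ of probabilities on $\mathcal F$ and a set of full measure on which $m_z=(H^*_{B,y,z})_*m_y$ whenever $y,z$ lie in the same atom of $\xi^*$ in $\Lambda^*$, for both $*=s$ and $*=u$.
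\end{lemma}

\begin{proof}
We use Ledrappier's theorem \cite{Ledrappier}. Let $F$ be an automorphism of a Lebesgue space, and let $\mathcal B_0$ be a $\sigma$-algebra with $F^{-1}\mathcal B_0\subset\mathcal B_0$ whose iterates generate. Consider a $\mathcal B_0$-measurable linear cocycle, log-integrable together with its inverse, whose extremal exponents coincide. Then every invariant probability of the projectivized cocycle that lifts the base measure has a $\mathcal B_0$-measurable disintegration.

By compactness there is a measurable family of probabilities on $\mathcal F$ with $m_{fx}=B(x)_*m_x$. Let $F=f^{n(\cdot)}$ be the first return map to $\Lambda^s$, and let $\mathcal B_0$ be given by $\xi^s$. By (P2), $n(\cdot)$ is constant on atoms and $\mathcal B_0$ is as required. Choose measurably a point $o(x)$ in each atom $\xi^s(x)$. The cocycle
\[
H^s_{B,Fx,o(Fx)}\,B^{(n(x))}(x)\,H^s_{B,o(x),x}=H^s_{B,F(o(x)),o(Fx)}\,B^{(n(x))}(o(x))
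\]
is constant on atoms. It is log-integrable by Kac's formula and the boundedness of the holonomies. Its exponents on $\bigwedge^k\mathfrak l$ vanish, because $\|\mathrm{Ad}\,g\|=O(\cond g)$ and $B\in\sZ$. Hence $(H^s_{B,x,o(x)})_*m_x$ is almost surely constant on atoms. The same family $(m_x)$ works for $f^{-1}$.
\end{proof}

\subsection{Some facts about simple Lie groups}\label{s.lie}

Fix a Cartan decomposition $\fs=\mathfrak u\oplus\mathfrak p$, the associated Euclidean norm, and the maximal compact subgroup $U\subset S$ with its Haar probability. Every $W\in S$ is of the form $ue^{\ad Y}$ with $u\in U$ and $Y\in\mathfrak p$. Here $\ad Y$ is symmetric and $\|W\|=\|W^{-1}\|=e^{\|\ad Y\|}$. For $b=[v]\in\mathbb P(\fs)$ put
\[
\sigma(W,b)=\log\frac{|Wv|}{|v|},\qquad\text{so that}\quad\sigma(W^{-1},Wb)=-\sigma(W,b).
\]

\begin{lemma}\label{l.lie}
There are $\varepsilon_0\in(0,1)$, $c>0$ and a finite set $\Gamma\subset S$ such that:
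\begin{enumerate}
\item[(a)] if $\|W\|\le1+\varepsilon_0$, then $\int_U\sigma(uWu^{-1},b)\,du\ge c(\log\|W\|)^2$ for all $b$;
\item[(b)] if $W$ is close to $\Id$, then $\max_{g\in\Gamma}\log\|gWg^{-1}\|\ge c\|W-\Id\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $|v|=1$, let $Y$ be as above, and put $P=\ad(uY)$. Then
\[
\sigma(uWu^{-1},[v])=\log|e^Pv|=\langle Pv,v\rangle+\big(|Pv|^2-\langle Pv,v\rangle^2\big)+O(|Y|^3).
\]
The action of $U$ on $\mathfrak p$ is irreducible and nontrivial, so the first term has average zero. The second term is nonnegative. If its average vanished for some $Y\ne0$, then $v$ would be an eigenvector of all of $\ad\mathfrak p$. As $\mathfrak p$ generates $\fs$, the line $\R v$ would be an ideal, which is impossible. By compactness, that average is at least a constant times $|Y|^2$.

(b) The intersection $\bigcap_{g\in S}g^{-1}\mathfrak u$ is a proper ideal, hence zero. So the intersection over some finite set $\Gamma$ is zero. For $W=e^{\ad X}$ we have $\log\|gWg^{-1}\|=\|\ad(gX)_{\mathfrak p}\|+O(|X|^2)$, and (b) follows.
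\end{proof}

\subsection{Words with large Taylor coefficients}\label{s.words}

From now on $K$ is a large integer. Constants never depend on $K$, and $o(1)$ refers to $K\to\infty$.

Let $\cA$ be a finite alphabet. A word $w=a_1^{\epsilon_1}\dots a_n^{\epsilon_n}$, with $\epsilon_i=\pm1$ and not necessarily reduced, defines a map $\fs^{\cA}\to S$ by
\[
w(t)=e^{\epsilon_n\ad t_{a_n}}\cdots e^{\epsilon_1\ad t_{a_1}}=\Id+\sum_{k\ge1}w_k(t),
\]
where $w_k$ is homogeneous of degree $k$. We write $|w|=n$. Subwords are always contiguous. Let $\zeta=(\zeta_a)$ be independent and uniform in the unit ball of $\fs$, and put $\|w_k\|_2=(\Exp\|w_k(\zeta)\|^2)^{1/2}$.

A \emph{template} is a sequence $(a_1,\dots,a_n)$ in $\cA$. A \emph{corner} is an element of $\{\pm1\}^{\cA}$, and a \emph{pattern} is an element $\phi$ of $\{0,1\}^n$. Together they produce a word, as follows. For $i=1,\dots,n$, do nothing if $\phi_i=0$. If $\phi_i=1$, write the letter $a_i^\epsilon$, where $\epsilon$ is the $a_i$-coordinate of the current corner, and then change the sign of that coordinate.

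\begin{proposition}\label{p.growth}
For each $R\ge1$ there is an integer $D\ge R$ such that the following holds for large $K$ and $\#\cA=DK$. There is a template of length $n\in[K,K^{D+1}]$ such that, for every initial corner, all patterns except a proportion at most $e^{-n/\sqrt K}$ produce a word $w$ satisfying
\begin{equation}\label{e.large}
\|w_k\|_2\ge K^{(R+1)k}\qquad\text{for some }1\le k\le D.
\end{equation}
\end{proposition}

We first work with $2\times2$ matrices. Split $\cA$ into $D$ parts of size $K$. Let $\mathcal R$ be the quotient of $\R[x_a:a\in\cA]$ by the relations $x_ax_{a'}=0$ for $a,a'$ in the same part, including $a=a'$. The \emph{top part} of an element of $\mathcal R$ is its component of degree $D$, viewed as a vector of the Euclidean space $\R^{K^D}$.

Give the matrices
\[
\mathsf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\mathsf f=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
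\mathsf h=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
the weights $1,-1,0$. Let $\ell_{\mathsf e},\ell_{\mathsf f},\ell_{\mathsf h}$ denote the entries $(1,2)$, $(2,1)$, $(1,1)$ of a matrix. For $X\in\{\mathsf e,\mathsf f,\mathsf h\}$, an \emph{$X$-assignment} attaches one of the three matrices to each part of $\cA$, so that the total weight equals the weight of $X$. Let $X_a$ be the matrix attached to the part of $a$. Replacing $e^{\pm\ad t_a}$ by $\Id\pm x_aX_a$ turns a word into a matrix $W\in\mathrm{SL}(2,\mathcal R)$. Define
\[
z(W)=\text{top part of }\ell_X(W),\qquad \overline W=W-z(W)X.
\]
By the weight condition, the top part of $W$ is a multiple of $X$ if $X\ne\mathsf h$. If $X=\mathsf h$ it is diagonal, and $\det W=1$ expresses its trace through the coefficients of lower degree. In all cases, $\overline W$ is determined by the $O(K^{D-1})$ coefficients of $W$ of degree less than $D$. For words of length $K^{O(1)}$, all coefficients are integers of size $K^{O(1)}$.

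\begin{lemma}\label{l.doubling}
Let $D\ge2$ be a power of two and $\theta_D=D(\log_2D-1)/4$. There are
\[
n=K^{D+o(1)},\qquad E=K^{D+o(1)},\qquad\Theta=K^{\theta_D+o(1)}
\]
and, for each $X$, an $X$-assignment and a template of length $n$ with the following property. For every initial corner and every $y\in\R^{K^D}$, a uniformly random pattern gives $|z(W)-y|\le\Theta$ with probability at most $e^{-E}$.
\end{lemma}

\begin{proof}
Choose $X',X''\in\{\mathsf e,\mathsf f,\mathsf h\}$ with $[X',X'']=c_XX$ and $c_X\in\{1,2\}$.

\emph{The case $D=2$.} Attach $X'$ and $X''$ to the two parts. The template concatenates the $K^2$ blocks $(a,a',a,a')$, with $a$ in the first part and $a'$ in the second. Call a block closed if its four bits satisfy $\phi_1=\phi_3$ and $\phi_2=\phi_4$. The blocks are closed independently, each with probability $1/4$. A closed block does not change the corner. Its product is the central element $\Id\pm c_Xx_ax_{a'}X$ if all four bits equal $1$, and is $\Id$ otherwise.

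Condition on the set of closed blocks and on the bits of the other blocks. The coordinates of $z(W)$ indexed by closed blocks are then independent, with atoms of mass at most $3/4$. So each value of $z(W)$ has probability at most $(15/16)^{K^2}$. As $z(W)$ is an integer vector, we can take $\Theta=1/3$.

\emph{From $D$ to $2D$.} Let $n,E,\Theta$ be the numbers for $D$. Use the data for $X'$ on the first $D$ parts and the data for $X''$ on the last $D$ parts. Put $L=\lfloor E/\log^2K\rfloor$ and alternate the two templates $L$ times. The new length is $2Ln=K^{2D+o(1)}$, and $W=W_L''W_L'\cdots W_1''W_1'$.

The \emph{record} of a pattern consists of the corners at the beginning of the $2L$ blocks and the matrices $\overline W_i',\overline W_i''$. At most $\exp O(LK^{D-1}\log K)$ records occur. Fix one of them. Let $z_i'$ and $z_i''$ be the values of $z$ obtained by running each block from its recorded corner, with its own random bits. These $2L$ vectors are independent, and each satisfies the inductive bound. Put
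\[
V_i'=\overline W_i'+z_i'X',\qquad V_i''=\overline W_i''+z_i''X'',\qquad V=V_L''V_L'\cdots V_1''V_1',
\]
using the recorded matrices. Then $V=W$ whenever the pattern has the fixed record. So it suffices to estimate the top part $z(V)$ of $\ell_X(V)$ and to sum over records.

Each $z_i'$ is annihilated by all variables of the first $D$ parts. Therefore
\begin{equation}\label{e.bilinear}
z(V)=y_0+\sum_{i=1}^Lz_i'\otimes y_i,
\end{equation}
where $y_0$ depends only on $(z_j'')$ and $y_i\in\R^{K^D}$ is the top part, in the last $D$ parts, of $\ell_X(V_L''\cdots V_i''X'V_{i-1}''\cdots V_1'')$. Expanding this product in the same way gives
\[
y_i=\mathrm{const}_i+\ell_X(X''X')\sum_{j\ge i}z_j''+\ell_X(X'X'')\sum_{j<i}z_j''.
\]
So the vectors $d_i=y_{i+1}-y_i=\mathrm{const}_i'+c_Xz_i''$, for $i<L$, are independent and have norm $K^{O(1)}$.

Inside a ball of radius $K^{O(1)}$, the $\Theta/2$-neighborhood of a subspace of dimension at most $L$ is covered by $K^{O(L)}\le e^{E/2}$ balls of radius $\Theta$. Hence, given $d_1,\dots,d_{i-1}$, the vector $d_i$ is within $\Theta/2$ of their span with probability at most $e^{-E/2}$. Outside an event of probability $2^Le^{-EL/6}$, this happens for fewer than $L/3$ indices. Fix $(z_j'')$ outside that event.

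Some $k\ge L/2$ of the $d_i$ now span a volume at least $(\Theta/2)^k$. This bounds from below the product of the $k$ largest singular values of the matrix $(d_i)$, each of which is at most $K^{O(1)}$. So at least $cL/\log K$ of them exceed $\Theta/4$. The matrix $(d_i)$ is the product of $(y_i)$ and a matrix of norm at most $2$. It follows that there is an orthogonal projection $\Pi$ of $\R^L$, of rank $L'=\lfloor L/\log^2K\rfloor$, with
$|\sum v_iy_i|\ge\frac\Theta8|\Pi v|$ for all $v\in\R^L$.

The Bourgain--Tzafriri restricted invertibility theorem, in the form \cite[Theorem 2]{SS}, provides a set $\cJ$ of $\lfloor L'/4\rfloor$ coordinates such that $|\Pi v|\ge\frac12\sqrt{L'/L}\,|v|$ for all $v$ supported on $\cJ$. With $\lambda=\frac{\Theta}{16}\sqrt{L'/L}$, we obtain
\[
\Big|\sum_{i\in\cJ}v_i\otimes y_i\Big|^2\ge\lambda^2\sum_{i\in\cJ}|v_i|^2\qquad\text{for all }v_i\in\R^{K^D}.
\]
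Put $\Theta'=\lambda\Theta\sqrt{\#\cJ}/4$ and condition also on the $z_i'$ with $i\notin\cJ$. By \eqref{e.bilinear}, if two values of $(z_i')_{i\in\cJ}$ both give $|z(V)-y|\le\Theta'$, then at least half of their components differ by at most $\Theta$. So this event has conditional probability at most $2^{\#\cJ}e^{-E\#\cJ/2}$.

Summing over records, the probability that $|z(W)-y|\le\Theta'$ is at most
\[
e^{O(LK^{D-1}\log K)}\big(2^Le^{-EL/6}+2^{\#\cJ}e^{-E\#\cJ/2}\big)=\exp(-K^{2D+o(1)}).
\]
Finally, $\Theta'=K^{2\theta_D+D/2+o(1)}$ and $2\theta_D+D/2=\theta_{2D}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.growth}]
Choose $D$ with $\theta_D>(R+2)D$, and take the template of Lemma~\ref{l.doubling} for any $X$. Since $E\ge n/\sqrt K$, it is enough to show that $|z(W)|\le\Theta$ when \eqref{e.large} fails.

Use orthonormal coordinates on $\fs$. A monomial of degree $k$ involving $k$ distinct vectors $\zeta_a$ has $L^2$ norm bounded below, and it is orthogonal to all other monomials of degree $k$. So its coefficient in $w_k$ is $O(K^{(R+1)k})$.

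Call a matrix over $\mathcal R$ moderate if its coefficients of degree $k$ are $O(K^{(R+1)k})$ for each $k$. A product of two moderate matrices is moderate, since a monomial has at most $2^D$ factorizations. Embed $\mathfrak{sl}(2,\R)$ in $\fs$ and substitute $t_a=x_aX_a$. Then $w(t)$ is moderate, and it equals $\exp\ad(\log W)$ by the Campbell--Hausdorff formula. All these series stop at degree $D$, and $\ad$ is injective. Hence $\log W$ and $W$ are moderate, and $|z(W)|=O(K^{(R+1)D+D/2})\le\Theta$.
\end{proof}

\subsection{From Taylor coefficients to expansion}\label{s.active}

Keep $R$ and $D$ as above. A \emph{test family} is a random family of vectors
\[
t_a=\tau\,u\,g\,\zeta_a\in\fs.
\]
Here $\tau$ is uniform among the powers of $2$ in $[K^{-D-2},K^{-R}]$, $u$ is Haar distributed in $U$, $g$ is uniform in $\Gamma$, and all choices are independent. The variables $\tau,u,g$ are common to all indices.

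Let $\chi_w(t)=1$ if $\|v(t)\|\le1+\varepsilon_0$ for every subword $v$ of $w$, and let $\chi_w(t)=0$ otherwise. Put
\[
\Sigma_w(t,b)=\chi_w(t)\,\sigma(w(t),b).
\]
This function is bounded by $1$ and uniformly Lipschitz in $b$. Note that $\chi_{w^{-1}}=\chi_w$.

\begin{proposition}\label{p.active}
There is $c_0>0$ such that, for large $K$, every word of length at most $K^{D+1}$ satisfying \eqref{e.large} has a subword $w$ with
\begin{equation}\label{e.active}
\Exp\,\Sigma_{w^{\pm1}}(t,b)\ge\frac{c_0}{\log K}\qquad\text{for all }b\in\mathbb P(\fs),
\end{equation}
where $t$ is a test family.
\end{proposition}

Words satisfying \eqref{e.active} will be called \emph{active}. The dyadic estimate in the proof follows the proof of the extension theorem for rough paths \cite{Lyons}.

\begin{proof}
Put $\gamma=1/(D+1)$ and $D'=4(D+1)$. Among the nonempty subwords $w$ and the degrees $1\le k_0\le D'$, choose a pair maximizing $\|w_{k_0}\|_2^{1/k_0}|w|^{-\gamma}$. Put $\Xi=\|w_{k_0}\|_2^{1/k_0}$. By \eqref{e.large} and the bound on the length,
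\[
K^R\le\Xi=O(K^{D+1}).
\]
Halve $w$ repeatedly, as evenly as possible. At level $l\le l_0=\lceil\log_2|w|\rceil$ this gives $2^l$ pieces of length at most $2^{1-l}|w|$, and pieces of level $l_0$ have at most one letter. Put $\delta_l=2^{-\gamma l/2}$. By maximality, a piece $v$ of level $l$ satisfies $\|v_k\|_2\le(2\Xi\delta_l^2)^k$ for $k\le D'$.

For polynomials of bounded degree on a convex body with normalized volume, the $L^p$ norms with $1\le p<\infty$ are equivalent, with constants independent of the body and its dimension \cite{Bourgain,Bobkov}. By the Paley--Zygmund inequality, $\|w_{k_0}(\zeta)\|\ge\Xi^{k_0}/2$ with probability at least a constant $2c_1>0$. By Markov's inequality with exponent $D'$, the bound
\begin{equation}\label{e.pieces}
\|v_k(\zeta)\|\le C_1(\Xi\delta_l)^k\qquad(1\le k\le D')
\end{equation}
fails for a given piece of level $l$ with probability $O(C_1^{-D'}4^{-l})$. Fix $C_1$ large. Then, with probability at least $c_1$, the lower bound for $w_{k_0}$ holds and \eqref{e.pieces} holds for all pieces. Fix such a $\zeta$.

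For $0<s\le1$, let $P_v(s)$ be the Taylor polynomial of degree $D'$ of $v(s\zeta/\Xi)$. Let $r_l$ be the maximum of $\|v(s\zeta/\Xi)-P_v(s)\|$ over the pieces of level $l$. By \eqref{e.pieces}, there is a constant $C_2$ with $\|P_v(s)-\Id\|\le C_2s\delta_l$ and
\[
r_{l_0}\le C_2(s\delta_{l_0})^{D'+1},\qquad
r_l\le(2+2C_2s+r_{l+1})\,r_{l+1}+C_2(s\delta_l)^{D'+1}.
\]
The last inequality comes from multiplying the two halves of a piece. Since $\delta_{l+1}^{D'+1}\le\delta_l^{D'+1}/4$, downward induction gives $r_l\le4C_2(s\delta_l)^{D'+1}$ for all $s$ below a small constant. Every subword of $w$ is a concatenation of pieces, with at most two of each level. Hence
\begin{equation}\label{e.near}
\|v(s\zeta/\Xi)-\Id\|=O(s)\quad\text{for every subword $v$ of $w$.}
\end{equation}

The polynomial $P_w-\Id$ has a coefficient of norm at least $1/2$. By equivalence of norms on polynomials of degree at most $D'$,
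\[
\max_{0\le i\le D'}\|P_w(2^{-i}s)-\Id\|\ge c\,s^{D'},
\]
whereas $r_0=O(s^{D'+1})$. Choose $s$ within a factor $2$ of a sufficiently small constant, and such that $s/\Xi$ is a power of $2$. Then for some $\tau=2^{-i}s/\Xi\in[K^{-D-2},K^{-R}]$, the norm $\|w(\tau\zeta)-\Id\|$ is bounded below by a positive constant. By \eqref{e.near} and Lemma~\ref{l.lie}(b), for some $g\in\Gamma$ we have $\chi_w(\tau g\zeta)=1$, and $\log\|w(\tau g\zeta)\|$ is bounded below by a positive constant.

Such triples $(\tau,g,\zeta)$ have probability at least $c/\log K$. Now average over $u$, which does not affect $\chi_w$. By Lemma~\ref{l.lie}(a), the average of $\Sigma_{w^{\pm1}}(t,b)$ is nonnegative for every triple, and is at least a positive constant for these triples.
\end{proof}

\subsection{The random perturbation}\label{s.pert}

Fix an integer $\beta\ge1$. Put $R=(\beta+1)(r+2)+2$, let $D$ be given by Proposition~\ref{p.growth}, and set
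\[
\rho=K^{-\beta},\qquad q=K^8,\qquad T=K^9,\qquad J=K^{16},\qquad p=K^{-62}.
\]
Take a uniformly random translate of the grid of cubes of side $\rho$ in $\R^N$. The \emph{cells} are the concentric cubes of side $(1-1/K)\rho$ that meet $M$. For each cell $\cc$, let $\varphi_\cc$ be a smooth bump function that equals $1$ on $\cc$, is supported in its grid cube, and has $C^{r+2}$ norm $O((K/\rho)^{r+2})$.

We form $J$ \emph{groups} of $q$ \emph{classes} each. Every cell independently joins any given class with probability $p$, and joins no class with probability $1-Jqp$. The grid and the classes make up the \emph{layout}.

Then we make the following choices, independently for each group. Choose an integer $k$ uniformly with $0\le k<\lfloor q/2\rfloor$. Choose uniformly two disjoint sets $\cI,\cA$ of classes of the group, with $\#\cI=k$ and $\#\cA=DK$. Choose a test family $(t_\cc)$ indexed by the cells of the classes in $\cA$. All remaining cells get $t_\cc=0$. Define
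\[
\psi=\sum_\cc\varphi_\cc\,t_\cc\colon M\to\fs\subset\mathfrak g.
\]
For large $K$ we have $\|\psi\|_{C^{r+2}}\le1/K$. The construction does not involve $f$ or $\mu$.

\begin{proposition}\label{p.key}
Suppose that $\beta\kappa>120+7N/\vartheta$, and let $\sU$ be as in Lemma~\ref{l.hol}. With probability tending to $1$ as $K\to\infty$, the layout has the following property. For each $A\in\sU$, outside an event of conditional probability at most $e^{-K^{11}}$, no $B\in\sU\cap\sZ$ satisfies
\begin{equation}\label{e.close}
\|B-Ae^\psi\|_{C^0}\le e^{-K^{10}}.
\end{equation}
\end{proposition}

The proof occupies the rest of this subsection and the next one.

Fix a subset of $\Lambda^s\cap\Lambda^u$ of measure more than $3/4$ on which Lemma~\ref{l.entropy} holds uniformly. Let $M'$ be the part of it covered by cells. With probability $1-O(1/K)$ the grid satisfies $\mu(M')\ge1/2$, and we fix such a grid. Let $\mu'$ be the normalized restriction of $\mu$ to $M'$.

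Let $\mathcal Q$ be a partition of $M$ into $O(K^{7N/\vartheta})$ sets of diameter at most $K^{-7/\vartheta}$. The atoms of $\xi^*\vee\mathcal Q$ restricted to $M'$ are called \emph{plaques}. Let $x^*\colon(M',\mu')\to(\cX^*,\bar\mu^*)$ be the quotient map onto the space of plaques. Call $z\in M'$ \emph{clean} if, for $0<|i|\le T$, the point $f^iz$ does not lie in a grid cube whose cell belongs to a class.

\begin{lemma}\label{l.layout}
With probability $1-O(K^{-2})$, every class $a$ has a measure $\mu_a\ll\mu$, carried by the clean points of its cells, with mass at least $1-K^{-3}$ and with $(x^*)_*\mu_a\le\bar\mu^*$ for $*=s,u$.
\end{lemma}

\begin{proof}
Let $\mu'_x$ be the conditional measure on the plaque $x\in\cX^*$. By Lemma~\ref{l.entropy},
\[
\int\sum_\cc\mu'_x(\cc)^2\,d\bar\mu^*(x)\le\int\frac{(N\rho)^\kappa\,d\mu'(z)}{\mu^*_z(\mathcal Q(z)\cap M')}\le2(N\rho)^\kappa\,\#\mathcal Q\le K^{-120}.
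\]
So the random function $p^{-1}\sum_{\cc\in a}\mu'_x(\cc)$ has mean $1$ and integrated variance at most $K^{-58}$. By Lemma~\ref{l.entropy} again, a point of $M'$ does not return to its own grid cube at times $0<|i|\le T$. So the probability that it lies in class $a$ and is not clean is at most $p\cdot2TJqp=2pK^{-29}$.

Let $\tilde\mu_a$ be the restriction of $p^{-1}\mu'$ to the clean points of class $a$, and let $\phi^*_a$ be the density of its projection to $\cX^*$. We have shown that $\Exp\|\phi^*_a-1\|_{L^1}\le3K^{-29}$. There are $K^{24}$ classes. So with probability $1-O(K^{-2})$, all of them satisfy $\|\phi^s_a-1\|_{L^1}+\|\phi^u_a-1\|_{L^1}\le K^{-3}$. Take
$\mu_a=\tilde\mu_a/\max(1,\phi^s_a\circ x^s,\phi^u_a\circ x^u)$.
\end{proof}

Fix such a layout and fix $A\in\sU$. All constants below are uniform in both. Put $\cX=\cX^u\sqcup\cX^s$ and $\bar\mu=\frac12(\bar\mu^u+\bar\mu^s)$. Choose measurably a clean point $o(x)$ in almost every plaque $x$ whose clean points have positive conditional measure. For clean $z$, define
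\[
h^*(z)=\varrho\big(H^*_{A,\,o(x^*(z)),\,z}\big).
\]
Fix a left invariant Riemannian metric on $S$. By \eqref{e.hol} with $n=0$, these holonomies lie in $G^0$, and $h^*(z)$ is within $K^{-6}$ of $\Id$.

\begin{lemma}\label{l.model}
Suppose that $B\in\sU\cap\sZ$ satisfies \eqref{e.close}. Then there are measurable families of probabilities $m(x)$ on $\mathbb P(\fs)$, for $x\in\cX$, and of elements $B[z]\in S$, such that for almost every clean $z$
\[
m(x^s(z))=B[z]_*m(x^u(z)),\qquad B[z]=h^s(z)^{-1}e^{\ad\psi(z)}h^u(z)+O(e^{-cT}).
\]
\end{lemma}

\begin{proof}
Write $o^*=o(x^*(z))$. The function $\psi$ vanishes at the iterates of order $0<|i|\le T$ of $z$ and of $o^*$. Apply \eqref{e.hol} with $n=T$ to $A$ and to $B$, and note that $e^{O(T)-K^{10}}\le e^{-T}$. This gives
\[
H^u_{B,o^u,z}=H^u_{A,o^u,z}+O(e^{-cT}),\qquad
H^s_{B,o^s,z}=e^{-\psi(z)}H^s_{A,o^s,z}\,e^{\psi(o^s)}+O(e^{-cT}).
\]
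Let $m(x^u(z))$ and $m(x^s(z))$ be the projections to $\mathbb P(\fs)$ of the images of $m_z$ under $(H^u_{B,o^u,z})^{-1}$ and $e^{\psi(o^s)}(H^s_{B,o^s,z})^{-1}$, respectively. By Lemma~\ref{l.ip}, they depend only on the plaque. Define $m$ arbitrarily on the remaining plaques, and put
$B[z]=\varrho\big(e^{\psi(o^s)}(H^s_{B,o^s,z})^{-1}H^u_{B,o^u,z}\big)$.
\end{proof}

\subsection{Paths of plaques}\label{s.paths}

We now realize active words as holonomies along paths. In Steps 1--3 we consider a single group of classes, and nothing depends on the values $t_\cc$.

\subsubsection*{Step 1: a graph that removes the holonomy of $A$}

Let $\mathbb B'\subset\mathbb B$ be the balls around $\Id$ in $S$ of radii $K^{-3}$ and $K^{-3}+K^{-6}$. Normalize the Haar measure so that $\mathbb B$ has mass $1$. The space of \emph{vertices} is $\cX\times\mathbb B$, with the probability $\eta=\bar\mu\times\mathrm{Haar}$.

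An \emph{edge} of class $a$ is a triple $(z,h,\pm)$, with $z$ a clean point of class $a$ and $h\in\mathbb B'$. The edge $(z,h,+)$ goes
\[
\text{from }\big(x^u(z),h^u(z)^{-1}h\big)\text{ to }\big(x^s(z),h^s(z)^{-1}h\big),
\]
and $(z,h,-)$ is its reverse. Give each orientation the measure $\frac12\mu_a\times\mathrm{Haar}$. The resulting measure on the edges of class $a$ is symmetric, that is, invariant under reversal. Its mass is $1-O(K^{-3})$, and the law of its starting vertex is at most $\eta$.

A path is a finite sequence of consecutive edges, or a single vertex. A \emph{flow} is a finite measure on paths that gives zero mass to the paths using any prescribed null set of edges. It is \emph{stationary} if both endpoints have law $\eta$. Two stationary flows $Q,Q'$ have a stationary concatenation $Q*Q'$, in which the two paths are independent given their common vertex. Write $\check Q$ for the reverse of $Q$. Adding single vertices to the edge measure of class $a$ gives a symmetric stationary flow $E_a$.

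Partition $\mathbb B'$ into $e^{O(\sqrt K)}$ \emph{boxes} of diameter at most $e^{-\sqrt K}$, and mark a point in each. The \emph{type} of $(z,h,\pm)$ consists of the cell of $z$, the box of $h$, and the sign. A single vertex has type $\emptyset$. The set $\Omega$ of types satisfies $\log\#\Omega=O(\sqrt K)$.

\subsubsection*{Step 2: moves that preserve the types}

We use an entropy increment argument, in the spirit of the entropy theory of random walks \cite{KV}. For a stationary flow $Q$, let $\pi^Q_a(v)$ be the law of the type of the second factor of $Q*E_a$, given the starting vertex $v$. For a set $\cI$ of classes, put
\[
\mathsf H_a(\cI)=\sup_Q\int H(\pi^Q_a(v))\,d\eta(v)\in[0,\log\#\Omega].
\]
Here $H$ is Shannon entropy, and $Q$ ranges over the stationary flows on paths with at most $4^{\#\cI}$ edges, all of classes in $\cI$. This quantity is nondecreasing in $\cI$. Call $(\cI,\cA)$ \emph{good} if
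\[
\mathsf H_a(\cI\cup\{a'\})-\mathsf H_a(\cI)\le K^{-5}\qquad\text{for all distinct }a,a'\in\cA.
\]
Let $\bar{\mathsf H}_k$ be the average of $\mathsf H_a(\cI)$ over $\#\cI=k$ and $a\notin\cI$. Given $k$, the expected sum of the above differences is $DK(DK-1)(\bar{\mathsf H}_{k+1}-\bar{\mathsf H}_k)$. Its average over $k$ telescopes, and is $O(K^{5/2}/q)=O(K^{-11/2})$. So $(\cI,\cA)$ is good with probability at least $1/2$.

Fix a good pair. For $a\in\cA$ choose $Q_a$ attaining $\mathsf H_a(\cI)$ within $K^{-5}$, and put
\[
\pi_a=\pi_a^{Q_a},\qquad P_a=Q_a*E_a*\check Q_a.
\]
The flow $P_a$ is symmetric. Let $a'\ne a$, and write $v,v'$ for the endpoints of a path of $P_{a'}$. The flow $\frac12(Q_a+P_{a'}*Q_a)$ is admissible in the definition of $\mathsf H_a(\cI\cup\{a'\})$. Concavity of $H$ and Pinsker's inequality give
\begin{align*}
\mathsf H_a(\cI\cup\{a'\})&\ge\int H\Big(\frac{\pi_a(v)+\pi_a(v')}2\Big)dP_{a'}\\
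&\ge\int H(\pi_a)\,d\eta+\frac18\int\|\pi_a(v)-\pi_a(v')\|_1^2\,dP_{a'}.
\end{align*}
Therefore
\begin{equation}\label{e.almost}
\int\|\pi_a(v)-\pi_a(v')\|_1\,dP_{a'}\le4K^{-5/2}.
\end{equation}

A \emph{state} is a pair $(v,\omega)$, with $v$ a vertex and $\omega\in\Omega^{\cA}$. States carry the probability
\[
\hat\eta=d\eta(v)\prod_{a\in\cA}\pi_a(v)(\omega_a).
\]
An \emph{$a$-move} consists of a path of $P_a$ from $v$ to $v'$ whose middle factor is an edge, together with an $\omega\in\Omega^{\cA}$ such that $\omega_a$ is the type of that edge. It leads from $(v,\omega)$ to $(v',\omega')$, where $\omega'$ differs from $\omega$ only in the sign of $\omega_a$. Give the $a$-moves the measure
\[
\hat P_a=dP_a\cdot\prod_{a'\ne a}\min\big(\pi_{a'}(v)(\omega_{a'}),\,\pi_{a'}(v')(\omega_{a'})\big).
\]
This measure is symmetric, and the law of its starting state is at most $\hat\eta$. By \eqref{e.almost}, its mass is $1-O(K^{-3/2})\ge1-1/K$.

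A \emph{chain} $\gamma$ is a sequence of at most $K^{D+1}$ consecutive moves. Its word $w_\gamma$ has one letter $a^{\pm1}$ for each $a$-move, with the sign of the middle edge. The signs of the state form a corner (we give $\emptyset$ the sign $+$), and this corner evolves exactly as in Subsection~\ref{s.words}. The cell $\cc_a$ and the box of $\omega_a$ do not change along the chain. Let $h_a$ be the marked point of that box, and put
\[
t^\gamma_a=h_a^{-1}t_{\cc_a}\qquad\text{for the letters $a$ occurring in $w_\gamma$.}
\]
Call $\gamma$ active if $w_\gamma$ is active.

\subsubsection*{Step 3: many active chains}

We claim that there is a symmetric measure $\Pi$ on active chains, of mass at least $1/(2K)$, whose underlying paths form a flow and whose starting state has law at most $\hat\eta$.

By Zorn's lemma, take $\Pi$ maximal with all these properties except the mass bound. Suppose that its mass is less than $1/(2K)$. Then the set $\mathcal N$ of states where its starting density exceeds $1/2$ satisfies $\hat\eta(\mathcal N)\le1/K$. Delete from $\hat P_a$ the moves with an endpoint in $\mathcal N$. Complete what is left to a Markov transition preserving $\hat\eta$, by staying in place. We call staying in place a failure. It has probability at most $3/K$.

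Take the template $(a_1,\dots,a_n)$ of Proposition~\ref{p.growth}, a uniform pattern $\phi$, and an independent initial state of law $\hat\eta$. Apply the transition for $a_i$ whenever $\phi_i=1$. By stationarity, with probability at least $1/2$ there are at most $6n/K$ failures. In that case the word of the successful moves is produced by a pattern within Hamming distance $6n/K$ of $\phi$. The probability that $\phi$ is this close to an exceptional pattern for the initial corner is at most
\[
\exp\big(-n/\sqrt K+O(n\log K/K)\big)<1/2.
\]
So with positive probability the word satisfies \eqref{e.large}, and by Proposition~\ref{p.active} it has an active subword. Hence there is a fixed interval of times whose successful moves form an active chain with positive probability.

Let $\Pi'$ be the law of that chain restricted to this event. Both its endpoint laws are at most $\hat\eta$ and vanish on $\mathcal N$. So $\Pi+\frac14(\Pi'+\check\Pi')$ contradicts the maximality of $\Pi$. This proves the claim.

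\subsubsection*{Step 4: positive drift}

For the $j$-th group, let $\Pi_j$ be the measure of Step 3 if its pair $(\cI,\cA)$ is good, and let $\Pi_j=0$ otherwise. Disintegrate over the starting plaque, as $\Pi_j=\int\Pi_{j,x}\,d\bar\mu(x)$. Each $\Pi_{j,x}$ has mass at most $1$. Put
\[
F_j(x,b)=\int\Sigma_{w_\gamma}(t^\gamma,b)\,d\Pi_{j,x}(\gamma),\qquad
\Phi=\int\min_{b\in\mathbb P(\fs)}\frac1J\sum_{j=1}^JF_j(x,b)\,d\bar\mu(x).
\]
The random functions $F_j$ are independent, bounded by $1$, and uniformly Lipschitz in $b$.

Given $(\cI,\cA)$ and $\gamma$, the cells $\cc_a$ are distinct, and
\[
t_a^\gamma=\tau ug\cdot\big((ug)^{-1}h_a^{-1}ug\big)\zeta_{\cc_a}.
\]
The linear map in parentheses is $\Id+O(K^{-3})$. It changes the uniform law on the ball by $O(K^{-3})$ in total variation. As there are at most $DK$ letters, the law of $t^\gamma$ is within $O(K^{-2})$ of the law of a test family. By \eqref{e.active},
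\[
\Exp F_j(x,b)\ge\frac{c_0}{2\log K}\,\Exp(\text{mass of }\Pi_{j,x})\qquad\text{for all }b.
\]
The expected mass of $\Pi_j$ is at least $1/(4K)$. For fixed $x$, Hoeffding's inequality on a $1/J$-net of $\mathbb P(\fs)$ gives
\[
\Exp\max_b\Big|\frac1J\sum_j(F_j-\Exp F_j)(x,b)\Big|=O\big(\sqrt{\log J/J}\big)=O(K^{-7}).
\]
Hence $\Exp\Phi\ge2K^{-2}$. Changing the choices in one group changes $\Phi$ by at most $2/J$. By the bounded differences inequality \cite{McDiarmid},
\begin{equation}\label{e.drift}
\Phi\ge K^{-2}\quad\text{outside an event of probability at most }e^{-JK^{-4}/2}\le e^{-K^{11}}.
\end{equation}

\subsubsection*{Step 5: equal exponents force small drift}

Suppose that $B\in\sU\cap\sZ$ satisfies \eqref{e.close}, and use Lemma~\ref{l.model}. For an edge $(z,h,\pm)$ from $(x,g_0)$ to $(x',g_1)$, the matrix $B[z]^{\pm1}$ sends $m(x)$ to $m(x')$, and
\[
g_1^{-1}B[z]^{\pm1}g_0=\exp\big(\pm\ad(h^{-1}\psi(z))\big)+O(e^{-cT}).
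\]
For classes in $\cI$, the right side is $\Id+O(e^{-cT})$. For the middle edge of an $a$-move of a chain $\gamma$, it is $\exp(\pm\ad t^\gamma_a)+O(e^{-\sqrt K})$. A chain has at most $4^q$ edges and at most $K^{D+1}$ moves. Since $T=Kq$, the sum of all these errors is $O(K^{-3})$.

Let $B[\gamma]$ be the product of the matrices $B[z]^{\pm1}$ along $\gamma$. If $\chi_{w_\gamma}(t^\gamma)=1$, then every product of consecutive main terms has norm at most $2$. The elements of $\mathbb B$ at the two ends of $\gamma$ are $\Id+O(K^{-3})$. Expanding the product, we get in this case
\begin{equation}\label{e.product}
B[\gamma]=w_\gamma(t^\gamma)+O(K^{-3}).
\end{equation}

Since $\Pi_j$ is a flow, for $\Pi_j$-almost every chain from a plaque $x$ to a plaque $x'$ we have $B[\gamma]_*m(x)=m(x')$. So the bounded function
\[
\gamma\mapsto\chi_{w_\gamma}(t^\gamma)\int\sigma(B[\gamma],b)\,dm(x)(b)
\]
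changes sign when $\gamma$ is reversed. Its integral against the symmetric measure $\Pi_j$ is therefore zero. By \eqref{e.product},
\[
\Phi\le\frac1J\sum_j\iint F_j(x,b)\,dm(x)(b)\,d\bar\mu(x)=O(K^{-3}).
\]
Together with \eqref{e.drift}, this proves Proposition~\ref{p.key}. \qed

\subsection{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $A_0\in\sZ$ and apply Proposition~\ref{p.key} with $A=A_0$. It gives cocycles $A_0e^\psi\in\sU$, arbitrarily close to $A_0$, each with a neighborhood disjoint from $\sZ$. So $\sZ$ is nowhere dense. Since $\psi$ is smooth and $r$ is arbitrary, the same holds in $C^\infty(M,G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let the sequence $(\beta_l)$ take every positive integer value infinitely often. Choose $K_l$ large enough for the construction with $\beta_l$, and with $K_{l+1}\ge\exp(K_l^{11})$. Let $\psi_l$ be independent perturbations with parameters $(\beta_l,K_l)$. Put
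\[
\Psi_l=e^{\psi_1}\cdots e^{\psi_l},\qquad\Psi=\lim_l\Psi_l.
\]
Then $\|\Psi-\Id\|_{C^{r+2}}=O(1/K_1)$. So the law $\Prob$ of $\Psi$ has compact support in $C^{r,\nu}(M,G)$, as close to $\Id$ as we wish.

The set $\mathscr C\cdot\operatorname{supp}\Prob$ is compact. Its intersection with $\sZ$ is therefore covered by countably many balls $\sU'$, each concentric with a ball $\sU$ of Lemma~\ref{l.hol} and of half the radius. For each of them, consider the event that $A\Psi\in\sZ\cap\sU'$ for some $A\in\mathscr C$. It is analytic, hence measurable, and it suffices to show that it is null.

Fix $\beta$ as in Proposition~\ref{p.key}, take $l$ large with $\beta_l=\beta$, and write $K=K_l$. Condition on $\Psi_{l-1}$. The set $\mathscr C\Psi_{l-1}\cap\sU$ has a subset of cardinality $e^{O(K^{10})}$ that is $e^{-2K^{10}}$-dense in it for the $C^0$ distance. If $B=A\Psi\in\sU'$, then $A\Psi_{l-1}\in\sU$. So some $A'$ in that finite subset satisfies
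\[
\|B-A'e^{\psi_l}\|_{C^0}=O(e^{-2K^{10}}+1/K_{l+1})\le e^{-K^{10}}.
\]
By Proposition~\ref{p.key}, the event has probability at most $o(1)+e^{O(K^{10})-K^{11}}$. Let $l\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.sharp}}\label{s.sharp}

We vary the cocycle and the base together, as in the Baire arguments of \cite{BF}. Let $\mathcal M$ be the space of invariant probabilities. By \cite{Sigmund}, periodic measures are dense in $\mathcal M$, and ergodic, non-atomic, fully supported measures are residual. The integrated top exponent is upper semicontinuous on $\mathscr E\times\mathcal M$, so its zero set is a $G_\delta$. By the Kuratowski--Ulam theorem, it suffices to prove that this set is dense.

Fix $A\in\mathscr E$ and a small $\varepsilon>0$. For $s\in[0,\varepsilon]$, let $A_s$ be $A$ followed by the rotation of angle $s$. Lift the action of $A_s^{(n)}(x)$ on angles to $\R$, continuously in $s$. These lifts increase with $s$ and commute with the translation by $\pi$. Since $A(0)$ is conjugate to a rotation, the translation number of $A_\varepsilon(0)$ is strictly larger than that of $A(0)$.

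Hence there are $k$ and a neighborhood $O$ of $0$ such that, for $x\in O$, the lift of $A_\varepsilon^{(k)}(x)$ exceeds that of $A^{(k)}(x)$ everywhere by at least $\pi$. By monotonicity, the same holds for all iterates $n\ge k$. Let $x\in O$ be periodic and let $n\ge k$ be a multiple of its period. The translation number of $A_s^{(n)}(x)$ is continuous and non-constant in $s$, so it lies outside $\pi\mathbb Z$ for some $s$. For this $s$ the matrix is elliptic, and $A_s$ has zero exponent on the orbit of $x$.

Finally, every periodic measure close to a fully supported measure gives positive mass to $O$. So the periodic measures whose orbits meet $O$ are dense in $\mathcal M$. \qed

\end{document}
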